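\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
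\DeclareMathOperator{\im}{Im}

\title{On the existence of ultraviolet renormalons\\ in quantum electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that renormalised perturbation theory diverges in quantum electrodynamics on $\R^4$, with a massless photon and any fixed number of electron species, and that it has an ultraviolet renormalon. The coefficients of the vacuum polarisation shift of a hydrogen-like ground state grow factorially for almost every nuclear charge. For all charges close to the critical one we obtain their exact asymptotics, and a Borel singularity on the positive axis at the predicted place. The electron propagator at any fixed momentum diverges in almost every covariant gauge. The main ingredient is a solution of the Polchinski flow with BPHZ boundary conditions in a Banach space that separates logarithms from power corrections, with factorial bounds on both.
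\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the growth of the renormalised perturbation series of quantum electrodynamics (QED). Such series can be defined with the Polchinski flow \cite{Pol84} or with the Connes--Kreimer algebra \cite{CK00}. Bruned, Laubie and Minguella \cite{BLM26} recently showed, for a large class of Euclidean theories, that both constructions give the same coefficients. Their theorem concerns formal series. Whether the series converge is an older question, and for QED it goes back to Dyson \cite{Dys52}, who gave an argument
\begin{quote}
``which leads tentatively to the conclusion that all the power-series expansions currently in use in quantum electrodynamics are divergent after the renormalization of mass and charge.''
\end{quote}
That argument rests on the instability of the vacuum for imaginary charge, and it is not a proof.

We consider Euclidean QED with $N\ge1$ electron species of mass $m>0$, given by the action
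\[
\int_{\R^4}\frac14F_{\mu\nu}F_{\mu\nu}+\frac1{2\xi}(\partial\cdot A)^2+\sum_{i=1}^N\bar\psi_i(\slashed\partial+ig\slashed A+m)\psi_i .
\]
The expansion parameter is $a=g^2/16\pi^2=\alpha/4\pi$. We renormalise at zero momentum, so that $\alpha$ is the physical fine-structure constant. The transverse part of the photon propagator is the free one multiplied by a gauge-independent series
\[
d(|q|)=\sum_{n\ge0}a^nd_n(|q|),\qquad d_0=1 .
\]
We write $S_\xi$ for the electron propagator in the gauge $\xi$. For a series $f=\sum f_na^n$, we denote by $R(f)$ the radius of convergence of its Borel transform $\sum f_nu^n/n!$. If $R(f)<\infty$, then $f$ diverges for every $a\neq0$.

A mechanism for divergence was proposed by Lautrup, 't~Hooft and Parisi \cite{Lau77,tH79,Par78}. A chain of $n$ electron loops contributes $(\beta_0\log q^2)^n$ to $d_n$ at large momentum, where $\beta_0=4N/3$. Integrating this against a weight $|q|^{-2\gamma}$ in the variable $t=\log q^2$ gives
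\[
\int_0^\infty\e^{-\gamma t}(\beta_0t)^n\,\dd t=\frac{n!}{\gamma}\Big(\frac{\beta_0}{\gamma}\Big)^n .
\]
This suggests a Borel singularity at $u=\gamma/\beta_0$, called an ultraviolet renormalon. The difficulty is that there are factorially many other diagrams of the same order, with both signs, which could cancel the chain. We exclude this cancellation by using the exponent $\gamma$ as a complex variable. There are two natural situations in which it varies continuously. It depends on the nuclear charge in a relativistic atom, and on the gauge parameter in the electron propagator.

\subsection{Main results}

Consider a Dirac particle of mass $M$ in the field of a point nucleus of strength $\zeta=Z\alpha\in(0,1)$. Put $\gamma=\sqrt{1-\zeta^2}$ and $\kappa=2M\zeta$. The ground state density is proportional to $|x|^{2\gamma-2}\e^{-\kappa|x|}$, and its Fourier transform at $|q|=r$ is
\[
\rho_\gamma(r)=\frac{\sin\big(2\gamma\arctan(r/\kappa)\big)}{2\gamma\,(r/\kappa)\,(1+r^2/\kappa^2)^{\gamma}} .
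\]
The expectation in this state of the radiative correction to the Coulomb potential is
\begin{equation}\label{eq:lamb}
E=\sum_{n\ge1}E_na^n,\qquad E_n=-\frac{2\zeta}{\pi}\int_0^\infty d_n(r)\rho_\gamma(r)\,\dd r .
\end{equation}
This is the vacuum polarisation part of the Lamb shift, expanded at fixed $Z\alpha$. The term $E_1$ is the Uehling shift, see \cite{EGS01}. The term $E_n$ contains all $n$-loop diagrams of the photon propagator.

Some of our statements hold outside a \emph{polar} set, that is, a set of logarithmic capacity zero. Such a set has Hausdorff dimension zero.

\begin{theorem}\label{thm:lamb}
Let $N\ge1$ and $m,M>0$.
\begin{enumerate}
\item[(i)] There is $\gamma_0>0$ such that, for every $\gamma\in(0,\gamma_0)$,
\[
E_n\sim-K(\gamma)\,n!\;n^{\frac{9\gamma}{4N}}\Big(\frac{\beta_0}{\gamma}\Big)^n\qquad(n\to\infty),
\]
where $K(\gamma)=\frac M\gamma\,(1+O(\gamma))$ is positive.
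\item[(ii)] One has $R(E)>0$ for every $\gamma\in(0,1)$, and $R(E)<\infty$ for every $\gamma\in(0,1)$ outside a polar set.
\end{enumerate}
\end{theorem}

In case (i), the Borel transform blows up like $(\gamma/\beta_0-u)^{-1-9\gamma/(4N)}$ as $u\uparrow\gamma/\beta_0$. The renormalon is therefore present, it is the leading singularity, and the series is not Borel summable. This holds in particular for $N=1$.

We turn to the electron propagator, and write
\[
\frac{1}{4p^2}\tr\big(i\slashed p\,S_\xi(p)\big)=\sum_{n\ge0}c_n(\xi)\,a^n .
\]
Each $c_n$ is a polynomial in $\xi$ of degree at most $n$.

\begin{theorem}\label{thm:prop}
Let $N\ge1$, $m>0$ and $p\in\R^4\setminus\{0\}$. There is $\nu>0$ such that, for every $\xi\in\C$ outside a polar set,
\[
\limsup_{n\to\infty}\big(|c_n(\xi)|/n!^{\,\nu}\big)^{1/n}=\infty .
\]
In particular, in these gauges the series for $S_\xi(p)$ diverges for every $\alpha\ne0$.
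\end{theorem}

The divergence is not caused by our definition of the mass or of the electron field.

\begin{corollary}\label{cor:scheme}
Let $k(a)$ and $Z_\psi(a)$ be formal series that do not depend on $\xi$, with $k(0)=0$ and $Z_\psi(0)=1$. Replace $m$ by $m+k(a)$, multiply $S_\xi$ by $Z_\psi$, and expand again in $a$. Then Theorem~\ref{thm:prop} remains true. Moreover, $R(E)<\infty$ for all small $\gamma>0$ and for all $\gamma\in(0,1)$ outside a polar set.
\end{corollary}

This covers the pole mass and the $\overline{\rm MS}$ mass. For massless electrons, the lower bound for the propagator reaches the predicted position $1/\beta_0$ of the first ultraviolet renormalon.

\begin{theorem}\label{thm:massless}
Let $N\ge1$, $m=0$ and $p\neq0$. Fix a renormalisation scheme, with beta function $\beta$ and Landau gauge anomalous dimension $\gamma_\psi$. If $R(\beta)>1/\beta_0$ and $R(\gamma_\psi)>1/\beta_0$, then, for every $\xi\in\C$ outside a polar set,
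\[
\limsup_{n\to\infty}\big(|c_n(\xi)|/n!\big)^{1/n}\ge\beta_0 .
\]
\end{theorem}

The hypothesis holds in 't~Hooft's scheme, where $\beta$ is a polynomial and $\gamma_\psi=0$. In a scheme where it fails, $\beta$ or $\gamma_\psi$ itself grows at least at this rate.

These results have limits. The number $\gamma_0$ is not explicit, and we cannot show that the exceptional sets are empty. We thus say nothing about one prescribed light atom or one prescribed gauge. The series \eqref{eq:lamb} is a gauge-invariant part of the Lamb shift, not all of it. Our method does not reach quantities without a free exponent, such as the anomalous magnetic moment.

\subsection{Literature}

Divergence was proved by Jaffe for $P(\phi)_2$ \cite{Jaf65} and by de Calan and Rivasseau for $\phi^4_3$ \cite{CR82}. In four dimensions, the classical rigorous results are upper bounds. The Borel transform exists near the origin for $\phi^4_4$ \cite{CR81,DFR88} and for QED \cite{FHRW88}. Proofs by flow equations for $\phi_4^4$ were given by Keller \cite{Kel94} and Kopper \cite{Kop10}. The latter paper explains why the subtractions obstruct lower bounds. Renormalons are computed in physics from chains of loops, or in the limit $N\to\infty$. The exponent of $n$ in Theorem~\ref{thm:lamb} is the one predicted by Parisi's renormalisation group argument \cite{Par78}, which leaves open whether the prefactor vanishes. We refer to \cite{Ben99} for a review. We know of no earlier proof of divergence, or of a renormalon, for QED on $\R^4$ at fixed $N$.

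Section~\ref{sec:flow} uses the boundary conditions at infinite length scale that appear in \cite{KK96,BLM26}. Its multiscale analysis descends from \cite{GN85}, and we borrow the trimming of kernels from \cite{GMR21}. What we add is a norm that controls the large momentum expansion at all orders. Proving divergence for generic parameters by potential theory is an idea of Ilyashenko and P\'erez-Marco in the theory of normal forms \cite{Ily79,PM03}. The momentum space form of the gauge transformation used in Section~\ref{sec:massless} is known, see \cite{KT19}.

\section{Setting}

\subsection{The Polchinski flow for QED}

Except in Section~\ref{sec:massless}, we choose units such that $m,M,|p|\le1/4$. We fix $L=12^4$. Let $\Phi=(A,\psi,\bar\psi)$. Its free covariance in the Landau gauge $\xi=0$ is $G=(D,B)$, where
\[
D_{\mu\nu}(q)=\frac{q^2\delta_{\mu\nu}-q_\mu q_\nu}{q^4},\qquad B(q)=(i\slashed q+m)^{-1}.
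\]
Let $\chi$ be a function of Gevrey class $3/2$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\eta_j(q)=\chi(L^j|q|)-\chi(L^{j+1}|q|)$. We decompose $G=\sum_{j\in\Z}G_j$ with $D_j=\eta_jD$ for all $j$, and
\[
B_j=\eta_jB\quad(j\le-2),\qquad B_{-1}=\chi(|q|/L)B,\qquad B_j=0\quad(j\ge0).
\]
Thus $G_j$ lives on the length scale $L^j$.

For a covariance $H$, let $\Delta_H=\frac12\langle\partial_\Phi,H\partial_\Phi\rangle$ and
\[
\cR(H,V)=-\hbar\log\big(\e^{\hbar\Delta_H}\e^{-V/\hbar}\big)=V+\cN(H,V).
\]
Here $\cN$ is the sum over connected graphs with at least one line. A graph with $v$ labelled vertices and $k$ loops has weight $\pm\hbar^k/v!$. The Polchinski equation, in integrated form, reads
\begin{equation}\label{eq:semigroup}
\cR(H+H',V)=\cR\big(H',\cR(H,V)\big).
\end{equation}
Given an ultraviolet cutoff $j_0$, the effective actions are defined by $\cV_{j+1}=\cR(G_j,\cV_j)$ for $j\ge j_0$. The initial condition is $g\cI$, with $\cI=i\int\bar\psi\slashed A\psi$, plus local counterterms of dimension at most $4$. These are fixed by the \emph{BPHZ boundary condition}: the Taylor coefficients of $\cV_j-g\cI$ at zero momentum, of total dimension at most $4$, tend to $0$ as $j\to+\infty$.

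We keep field-independent terms only when we compute the vacuum energy. We also discard terms with one leg. Such a term is linear in $\int A$, and every photon covariance that we use vanishes near zero momentum, so it contributes to no graph.

Let $\cV^{(2)}$ be the limit of the Hessian of $\cV_j$ at $\Phi=0$, as $j_0\to-\infty$ and $j\to+\infty$. The two-point functions are $G-G\cV^{(2)}G$. Their $n$-loop term is proportional to $(\hbar g^2)^n$. We may therefore fix $g$ to be any small number, and regard them as series in $a=\hbar g^2/16\pi^2$.

\subsection{Results used at fixed order}\label{sec:facts}

We take the following classical results from the literature. They hold order by order, and none of them contains a bound that is uniform in $n$.

\medskip\noindent
\textbf{(F1) Renormalisability} \cite{KK96,FHRW88,BM77}. The above limits exist. They are the Green functions given by the Feynman rules of QED with the same normalisation conditions, and they satisfy the Ward identities. The photon propagator is $d(|q|)D(q)$, with $d_n$ continuous and $d_n(0)=0$ for $n\ge1$. The electron propagator $S_0=\sum a^nS_{0,n}$ has smooth coefficients of the form
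\[
S_{0,n}(q)=-\frac{i\slashed q}{q^2}\,h_n(|q|)+\text{a multiple of the identity}.
\]

\noindent
\textbf{(F2) Gauge dependence} \cite{LK56,Zum60,Col84}. The series $d$ does not depend on $\xi$. Keep the Landau gauge mass parameter, and subtract minimally the $\xi$-dependent factor of the field renormalisation. Then, for some constant $\mu>0$, the Landau--Khalatnikov--Fradkin identity holds in position space:
\[
S_\xi(x)=(\mu^2x^2)^{-\xi a}S_0(x).
\]

\noindent
\textbf{(F3) Large momenta} \cite{GML54,Wei60,Sym71,Col84}. Put $t=\log r^2$. As $r\to\infty$,
\[
d_n(r)=P_n(t)+O(r^{-1}),\qquad h_n(r)=Q_n(t)+O(r^{-1}),
\]
where $P_n,Q_n$ are polynomials in $t-\log m^2$. The series $\bar a(a,t)=\sum a^{n+1}P_n(t)$ solves the Gell-Mann--Low equation $\partial_t\bar a=\Psi(\bar a)$. Equivalently,
\begin{equation}\label{eq:CS}
\partial_t\bar a=\beta(a)\,\partial_a\bar a,\qquad\beta(a)=\sum_{k\ge0}\beta_ka^{k+2},\qquad\beta_0=\tfrac43N,\quad\beta_1=4N,
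\end{equation}
where $\beta$ and $\Psi$ have the same first two coefficients. In particular, the leading term of $P_n$ is $\beta_0^nt^n$. Moreover $Q_0=1$, $Q_1$ is constant, and for $n\ge2$ the leading term of $Q_n$ is
\begin{equation}\label{eq:Qlead}
-\big(\tfrac32+2N\big)\beta_0^{\,n-2}\,t^{n-1}.
\end{equation}
This is the resummation of the two-loop logarithm, whose coefficient can be found in \cite[Eq.~(54)]{ChR00}.

\medskip\noindent
\textbf{(F4) Massless electrons} \cite{BM77,Col84}. If $m=0$, then (F2) still holds, and
\[
S_0(x)=\frac{\slashed x}{2\pi^2x^4}\,f\big(a,\log(4/x^2)\big),\qquad\partial_tf=(\beta\partial_a+\gamma_\psi)f .
\]
The coefficients of $f(a,t)=1+O(a)$ are polynomials in $t$. One has $\gamma_\psi=O(a^2)$ and $\partial_tf=-(\frac32+2N)a^2+O(a^3)$.

\subsection{Gevrey series and polar sets}

Let $\cG$ be the set of series with $R(f)>0$. The norms $\|f\|_\rho=\sum|f_n|\rho^n/n!$ are submultiplicative, and $\|f\|_\rho\to|f_0|$ as $\rho\to0$ when $f\in\cG$. Hence $\cG$ is an algebra that contains $1/f$ and $\log f$ whenever $f\in\cG$ and $f_0\ne0$. It is also stable under $\partial_a$.

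\begin{lemma}\label{lem:gevrey}
Let $f(m)=\sum a^nf_n(m)$, where $f_n$ is holomorphic and bounded by $C^{n+1}n!$ in a disc around $m$. Let $k$ be a series with $k(0)=0$. If $k\in\cG$, then $f(m+k)\in\cG$, with bounds that depend only on $C$, $k$ and the disc. If $f_0'(m)\neq0$ and $f(m+k)\in\cG$, then $k\in\cG$.
\end{lemma}

\begin{proof}
For small $\rho$, the Taylor series $\sum_i\partial_m^if(m)k^i/i!$ converges in $\|\cdot\|_\rho$, which gives the first claim. For the second, put $\phi=f(m+k)$. The map $k'\mapsto k'+(\phi-f(m+k'))/f_0'(m)$ is a contraction of a small ball of series without constant term, if $\rho$ is small. Its fixed point is the unique formal solution, which is $k$.
\end{proof}

We use two results of potential theory \cite[Theorems 3.4.3 and 5.5.7]{Ran95}.

\medskip\noindent
\textbf{(P1)} Let $v_n$ be subharmonic on a domain and locally uniformly bounded above, and let $v=\limsup v_n$. The upper semicontinuous regularisation $v^*$ is subharmonic or identically $-\infty$, and $v=v^*$ outside a polar set. If $v^*\le c$ everywhere, then $\limsup\sup_Kv_n\le c$ for every compact set $K$.

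\medskip\noindent
\textbf{(P2)} For every compact non-polar set $K\subset\C$ there is $C$ such that every polynomial $P$ of degree at most $n$ satisfies $\sup_{|z|\le1}|P|\le C^n\sup_K|P|$.

\medskip
Recall also that a countable union of Borel polar sets is polar, and that a subharmonic function which is not identically $-\infty$ is finite outside a polar set.

\section{Large-order bounds with the Polchinski flow}\label{sec:flow}

The goal of this section is Proposition~\ref{prop:main}. It bounds the Mellin transforms of $d_n$ and $h_n$ by $C^{n+1}n!$ on a fixed domain that surrounds their first pole. Constants $C$ may depend on $L$, $N$ and $m$, but never on the scale, the loop order or the number of legs. All the estimates hold uniformly, with holomorphic dependence, when $m$ varies in a small complex disc around its positive value.

\subsection{Kernels}

A \emph{leg} is a derivative $\partial^k$, with $|k|\le3$, of a component of $\Phi$. Its dimension is $1+|k|$ for a photon and $\frac32+|k|$ for an electron. A \emph{type} $\tau$ is a finite sequence of legs, an even number of which are electrons. Its total dimension $[\tau]$ is an integer. A \emph{kernel} $K$ with $n$ legs assigns to each type of length $n$ a translation-invariant complex measure $K_\tau$ on $(\R^4)^n$. It represents the functional obtained by integrating the product of the legs against $K_\tau$ and summing over $\tau$. We set
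\[
|K|=\sum_\tau\int\e^{\sqrt{\diam(x_1,\dots,x_n)}}\,|K_\tau|(\dd x),
\]
where the integral is taken per unit volume. A kernel with no leg is a number. For a covariance $H$ we set
\[
|H|=\max\Big(\sup_x|\partial^kH(x)|+\int\e^{\sqrt{|x|}}|\partial^kH(x)|\,\dd x\Big),
\]
with the maximum over components and over $|k|\le6$. This is finite if the Fourier transform of $H$ has compact support and Gevrey class $3/2$, since $H$ then decays like $\e^{-c|x|^{2/3}}$.

A component $K_\tau$ is \emph{local} if it is supported on $x_1=\dots=x_n$. A kernel is \emph{trimmed} if all its components with $[\tau]\le4$ are local. The trimming map $\sT$ removes the kernels with fewer than two legs, and leaves the components with $[\tau]\ge5$ unchanged. In a component with $[\tau]\le4$, it applies Taylor's formula of order $4-[\tau]$, with integral remainder, to the product of the legs along the segments from $x_1$ to $x_i$. This does not change the functional. It produces local terms of dimension at most $4$, and terms of dimension $5$ whose points lie in the convex hull of the original ones. No leg gets more than three derivatives, and the cost is a factor $C(1+\diam)^3$.

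With $j_+=\max(j,0)$, we rescale the effective actions by $V_j[\Phi]=\cV_j[\Phi^{(j)}]$, where
\[
A^{(j)}(x)=L^{-j}A(L^{-j}x),\qquad\psi^{(j)}(x)=L^{-3j/2-j_+/8}\,\psi(L^{-j}x),
\]
and likewise for $\bar\psi$. The extra factor $L^{-j_+/8}$ makes the vertex decay in the infrared. It costs nothing, because $B_j=0$ for $j\ge0$. The flow becomes
\begin{equation}\label{eq:flow}
V_{j+1}=\sS_j\sT\,\cR(\tilde G_j,V_j).
\end{equation}
The map $\sS_j$ shrinks distances by a factor $L$, and multiplies the mass per unit volume of $K_\tau$ by $L^{4-[\tau]}$. For $j\ge0$ it also multiplies by $L^{-1/8}$ for each electron leg. The rescaled covariance $\tilde G_j$ has photon part $\eta_0D$ for all $j$, and electron part $\eta_0(i\slashed q+L^jm)^{-1}$ for $j\le-2$.

The following bounds are immediate. On trimmed kernels with at least two legs, $|\sS_j|\le L^2$ and
\begin{equation}\label{eq:scaling}
\begin{aligned}
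&|\sS_j|\le L^{-1}&&\text{if }[\tau]\ge5,\\
&|\sS_j^{-1}|\le L^{-3/4}&&\text{if }[\tau]\le3,\\
&\sS_j=1\ \ (j<0),\qquad|\sS_j^{-1}|\le L^{1/4}\ \ (j\ge0)&&\text{if }[\tau]=4.
\end{aligned}
\end{equation}
Moreover, since $[\tau]\ge n$ and $(1+s)^3\e^{2\sqrt{s/L}}\le C\e^{\sqrt s}$, every kernel with $n$ legs satisfies
\begin{equation}\label{eq:ST}
|\sS_j\sT K|\le C\,2^{-n}|K|,
\end{equation}
even if the weight on the left-hand side is replaced by $\e^{2\sqrt{\diam}}$.

\subsection{Polynomials and power corrections}

We expect an $l$-loop kernel to be a polynomial in $j$ as $j\to-\infty$, up to a power correction. We build this into the norm. Put $w_l(j)=(l+|j|)^l$, with $w_0=1$. Then
\begin{equation}\label{eq:weights}
w_lw_{l'}\le w_{l+l'},\qquad w_l(j\pm1)\le\e\,w_l(j),\qquad k!\,w_{l-k}(j)\le(l+|j|)^{l-1}\quad(1\le k\le l),
\end{equation}
where the last inequality follows from $k!\le k^{k-1}$. For $\theta\ge0$, let $\pi_j^\theta=L^{j/2}$ if $j<0$, and $\pi_j^\theta=L^{-\theta j}$ if $j\ge0$. Let $\cS_l^\theta$ be the space of sequences $(x_j)_{j\in\Z}$, with values in a given Banach space, of the form
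\[
x_j=P(j)\mathbf 1_{j<0}+r_j,\qquad\|x\|_{l,\theta}=\sup_{j\in\Z}\frac{|P(j)|}{w_l(j)}+\sup_{j\in\Z}\frac{|r_j|}{\pi_j^\theta w_l(j)}<\infty,
\]
where $P$ is a polynomial. The decomposition is unique, $P$ has degree at most $l$, and $\cS_l^\theta$ is complete. We call $P$ the \emph{polynomial part} of $x$.

\begin{lemma}\label{lem:seq}
The following bounds are uniform in $l$.
\begin{enumerate}
\item[(a)] A bilinear map of norm $1$, applied at each $j$, maps $\cS_l^\theta\times\cS_{l'}^{\theta'}$ to $\cS_{l+l'}^{\theta+\theta'}$ with norm at most $1$.
\item[(b)] For $\theta\le1/2$, the shift $(\Theta x)_j=x_{j-1}$ satisfies $\|\Theta^{\pm1}\|\le6L^{1/2}$ on $\cS_l^\theta$.
\item[(c)] Let $x\in\cS_l^{1/2}$ satisfy $|P(j)|\le A(l+|j|)^{l-1}$ for all $j$ if $l\ge1$, and $P=0$ if $l=0$. Let $s_j=1$ for $j<0$ and $|s_j|\le L^{1/4}$ for $j\ge0$. Then $y_j=\sum_{i\ge j}s_j\cdots s_ix_i$ satisfies $\|y\|_{l,1/2}\le C(A+\|x\|_{l,1/2})$.
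\end{enumerate}
\end{lemma}

\begin{proof}
For (a), multiply out and use \eqref{eq:weights}. For (b), the polynomial part and the remainder are shifted, at a cost of $\e$ and $\e L^{1/2}$ respectively. The remainder also receives the term $P(-1)$ at $j=0$ under $\Theta$, and the term $-P(0)$ at $j=-1$ under $\Theta^{-1}$. These obey the stated bound.

For (c) and $j\ge0$, we have $|y_j|\le C\|x\|L^{-j/2}w_l(j)\sum_k(\e L^{-1/4})^k$, and $\e L^{-1/4}<1/2$. For $j<0$,
\[
y_j=\Big[y_0+\sum_{i<0}r_i+\sum_{j\le i<0}P(i)\Big]-\sum_{i<j}r_i .
\]
The last sum is at most $C\|x\|L^{j/2}w_l(j)$. The bracket is a polynomial in $j$. Its first two terms are at most $C\|x\|w_l(0)$. Its third term equals $-\sum_{0\le i<j}P(i)$ when $j\ge0$, so for every $j\in\Z$ it is at most $A|j|(l+|j|)^{l-1}\le Aw_l(j)$.
\end{proof}

The sequence $\tilde G$ belongs to $\cS_0^0$. Its polynomial part is the massless covariance multiplied by $\eta_0$, and its remainder is $O(L^j)$ as $j\to-\infty$.

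Let $V=\sum_{l,n}\hbar^lV^{l,n}$, where $V^{l,n}$ is a sequence of kernels with $n$ legs. For $\eps>0$ we put
\[
\|V\|_\theta=\sum_{l,n}\eps^l\|V^{l,n}\|_{l,\theta},\qquad\|V\|'_\theta=\sum_{l,n}\eps^l2^{-n}\|V^{l,n}\|_{l,\theta}.
\]
By \eqref{eq:ST}, $\|\sS\sT V\|_\theta\le C\|V\|'_\theta$. Let $\cN_{v,k}$ be the part of $\cN$ made of graphs with $v$ vertices and $k$ loops. It is multilinear in $v$ actions and $t=v-1+k$ covariances.

\begin{lemma}\label{lem:step}
If $\theta\le\theta_1+\dots+\theta_v$, then
\[
\|\cN_{v,k}(H_1,\dots,H_t;V_1,\dots,V_v)\|'_\theta\le16^t\eps^k\prod_{i=1}^t\|H_i\|_{0,0}\prod_{i=1}^v\|V_i\|_{\theta_i}.
\]
If $k\ge1$, the polynomial part obeys the same bound with $w_l(j)$ replaced by $(l+|j|)^{l-1}$. If $k=0$, $t\ge1$ and all $H_i=\tilde G$, the local components of dimension at most $4$ of $\sT\cN_{v,0}$ have zero polynomial part.
\end{lemma}

\begin{proof}
Fix a graph and a spanning tree in it. Bound the lines outside the tree by their supremum, and integrate along the tree. The diameter of the remaining legs is at most the sum of the diameters of the vertices and the lengths of the tree lines. As the square root is subadditive, the graph is a multilinear map of norm at most $1$. By Lemma~\ref{lem:seq}(a), it maps vertices of loop orders $l_i$ into $\cS^\theta_{l-k}$, where $l=k+\sum l_i$.

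Suppose that the vertices have $n'$ legs in total, so that the graph has $n=n'-2t$ legs. The number of graphs, divided by $v!$, is at most
\[
\frac1{v!}\binom{n'}{2t}(2t-1)!!\le2^{n'}\,2^t\,\frac{t!}{v!}\le2^{n'}4^tk!=2^n16^tk! .
\]
The factor $2^n$ is cancelled in $\|\cdot\|'_\theta$. The factor $k!$ is absorbed by the last inequality of \eqref{eq:weights}. This proves the first two claims.

The local components produced by $\sT$ are derivatives at zero momentum of the Fourier transform of the kernel. For a tree graph, this transform contains as a factor the covariance evaluated at a sum of external momenta. The polynomial part of $\tilde G$ vanishes near zero momentum, which proves the last claim.
\end{proof}

\subsection{The effective action}

The rescaled vertex is $\cI_j=gL^{-j_+/4}\cI$. It satisfies $\cI_{j+1}=\sS_j\cI_j$ and $\|(\cI_j)\|_{1/4}\le Cg$.

\begin{proposition}\label{prop:action}
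If $\eps$ and $g$ are small enough, the rescaled effective actions converge as $j_0\to-\infty$ to functionals represented by trimmed kernels $V_j=\cI_j+U_j$, with $\|U\|_{1/2}\le g$.
\end{proposition}

\begin{proof}
Equation \eqref{eq:flow} reads
\[
U_{j+1}=\sS_jU_j+X_j,\qquad X_j=\sS_j\sT\cN(\tilde G_j,\cI_j+U_j).
\]
We solve it from $-\infty$ for the irrelevant components, and from $+\infty$ for the local ones:
\begin{equation}\label{eq:sol}
U_j=\sum_{i<j}\sS_{j-1}\cdots\sS_{i+1}X_i\quad([\tau]\ge5),\qquad
U_j=-\sum_{i\ge j}\sS_j^{-1}\cdots\sS_i^{-1}X_i\quad([\tau]\le4).
\end{equation}

We first bound $X$. A graph with the single vertex $\cI_j$ has one leg, and is removed by $\sT$. A graph with at least two vertices takes values in $\cS^{1/2}_l$, since each vertex is in a space with $\theta=1/4$. Summing Lemma~\ref{lem:step} over $v$ and $k$, we find on the ball $\|U\|_{1/2}\le g$ that
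\[
\|X\|_{1/2}\le C(\eps+g)g,
\]
and that $U\mapsto X$ has Lipschitz constant $C(\eps+g)$. Here $C$ does not depend on $\eps$ or $g$. By the same lemma, both bounds hold for the polynomial part of the components with $[\tau]=4$ when $w_l(j)$ is replaced by $(l+|j|)^{l-1}$. This polynomial part vanishes for $l=0$.

We now bound the linear map \eqref{eq:sol}. For $[\tau]\ge5$ it is $(1-\Theta\sS)^{-1}\Theta$, and $\|\Theta\sS\|\le6L^{-1/2}\le1/2$ by \eqref{eq:scaling} and Lemma~\ref{lem:seq}(b). For $[\tau]\le3$ it is $-(1-\sS^{-1}\Theta^{-1})^{-1}\sS^{-1}$, and $\|\sS^{-1}\Theta^{-1}\|\le6L^{-1/4}=1/2$. For $[\tau]=4$ we use Lemma~\ref{lem:seq}(c). For small $\eps$ and $g$, the right-hand side of \eqref{eq:sol} is thus a contraction of the ball. Let $U$ be its fixed point.

It remains to identify $U$. The iteration started from $0$ never produces a kernel with $l=0$ and $n=2$. Therefore $X^{l,n}$ is a finite sum of graphs involving only the $U^{l',n'}$ with $(l',n')$ smaller than $(l,n)$ in lexicographic order, and \eqref{eq:sol} determines $U$ inductively. Run the same induction with $\tilde G_j$ replaced by $0$ for $j<j_0$. It gives kernels bounded by a polynomial in $|j|$ times $L^{-j_+/2}$, uniformly in $j_0$. They converge to those of $U$ as $j_0\to-\infty$, by dominated convergence. They solve the flow and are local of dimension at most $4$ at $j=j_0$. They also satisfy the BPHZ condition. Indeed, components with $[\tau]\ge5$ do not contribute to it, and undoing the scaling multiplies a local coefficient by at most $L^{j/4}$ for $j\ge0$. They are thus the effective actions with cutoff $j_0$.
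\end{proof}

\subsection{The two-point functions}

We recover $\cV^{(2)}$ from the vacuum energy. Add a small multiple of a test covariance $u$ to $G$, keeping the bare action fixed. By \eqref{eq:semigroup}, the first variation of the vacuum energy per unit volume is $\hbar\Delta_u\cV|_{\Phi=0}$ per unit volume. This is the pairing of $u$ with $\cV^{(2)}$, up to a factor $\hbar$ and a numerical constant. We call it the \emph{response} to $u$.

For $|z|\ge L^3$, let $\varpi_j=z^j$ if $j\le0$, and $\varpi_j=L^{3j}$ if $j\ge0$. We decrease $\eps$ and $g$ once more for the next lemma, and then keep them fixed.

\begin{lemma}\label{lem:response}
Let $u=\sum_ju_j$, where $u_j$ is supported in momentum space in the support of $\eta_j$, and has no electron part for $j\ge0$. Suppose that $u_j$, rescaled like $G_j$, equals $\varpi_j\hat u_j$ with $\hat u\in\cS_0^0$. Then there are scalar sequences $e^l$, holomorphic in $(z,\hat u)$, such that $\|e^l\|_{l,0}\le C\eps^{-l}\|\hat u\|_{0,0}$. For $|z|>L^4$, the response to $u$ is
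\begin{equation}\label{eq:response}
\sum_l\hbar^l\sum_{j\in\Z}\varpi_jL^{-4j}e^l_j .
\end{equation}
\end{lemma}

\begin{proof}
Insert $u_j$ in step $j$ of the flow, and write the first variation of $V_j$ as $\varpi_jY_j$. Differentiating \eqref{eq:flow} gives
\begin{equation}\label{eq:linear}
Y_{j+1}=\frac{\varpi_j}{\varpi_{j+1}}\big(\sS_jY_j+\sS_j\sT W_j\big),\qquad W_j=\partial_V\cN(\tilde G_j,V_j)Y_j+\partial_H\cN(\tilde G_j,V_j)\hat u_j .
\end{equation}
Lemma~\ref{lem:step} and Proposition~\ref{prop:action} give $\|W\|'_0\le C(\eps+g)\|Y\|_0+C\|\hat u\|_{0,0}$. We have $|\varpi_j/\varpi_{j+1}|\le L^{-3}$, $|\sS_j|\le L^2$ and $\|\Theta\|\le6L^{1/2}$. The part of \eqref{eq:linear} that is linear in $Y$ therefore has norm at most $6L^{-1/2}+C(\eps+g)\le1/2$. Its Neumann series solves \eqref{eq:linear} forwards from $-\infty$, with $\|Y\|_0+\|W\|'_0\le C\|\hat u\|_{0,0}$.

Let $e^l=W^{l,0}$ be the terms without legs. Step $j$ contributes $\varpi_jL^{-4j}e^l_j$ to the variation of the vacuum energy per unit of unscaled volume. This proves \eqref{eq:response} when $u$ is a finite sum and the cutoffs are finite. For $|z|>L^4$, the truncation and the cutoffs are removed at each fixed order by dominated convergence, as in the previous proof.
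\end{proof}

\begin{proposition}\label{prop:main}
The following bounds hold for all $n\ge0$.
\begin{enumerate}
\item[(a)] Let $\cO\ni0$ be a bounded domain contained in $\{\re\sigma>-1/8,\ |\im\sigma|<1/(2\log L)\}$. Let $\omega_\sigma(s)$ be holomorphic and bounded on $\cO\times\{|s|<1\}$. Let $f_n=d_n$ or $f_n=h_n$. Then
\[
J_n(\sigma)=\int_0^\infty\big(1-\chi(r/L)\big)f_n(r)\,r^{-2\sigma}\omega_\sigma(1/r)\,\frac{\dd r}r,\qquad\re\sigma>0,
\]
extends holomorphically to $\cO\setminus\{0\}$. For each $\delta>0$ there is $C$ such that $|J_n(\sigma)|\le C^{n+1}n!$ for $\sigma\in\cO$ with $|\sigma|\ge\delta$.
\item[(b)] If $\phi$ is holomorphic and bounded by $1$ in a fixed neighbourhood of $[0,2L]$, then
\[
\Big|\int_0^\infty\chi(r/L)\,d_n(r)\phi(r)\,\dd r\Big|\le C^{n+1}n! .
\]
\item[(c)] For $|q|\le2L$, one has $|S_{0,n}(q)|+|\nabla S_{0,n}(q)|\le C^{n+1}n!$.
\end{enumerate}
\end{proposition}

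\begin{proof}
The case $n=0$ is explicit, so let $n\ge1$ and $l=n+1$. Take $u=\varphi(|q|)u^0(q)$, where $u^0=D$ if $f_n=d_n$, and $u^0=B\,i\slashed q\,B$ if $f_n=h_n$. The propagators are $G-G\cV^{(2)}G$. The response to $u$ is thus a non-zero constant times
\[
\hbar\sum_{n\ge1}a^n\int_0^\infty\varphi(r)f_n(r)\,r^3\,\dd r .
\]
Recall that $a/\hbar$ is a fixed number, and note that $w_l(0)\le C^{n+1}n!$.

(a) Take $\varphi(r)=(1-\chi(r/L))r^{-4-2\sigma}\omega_\sigma(1/r)$, and use $1-\chi(|q|/L)=\sum_{j\le-2}\eta_j$. The hypothesis of Lemma~\ref{lem:response} holds with $z=L^{4+2\sigma}$ and
\[
\hat u_j=\eta_0(q)\,|q|^{-4-2\sigma}\,\omega_\sigma(L^j/|q|)\;u^0(q)\big|_{m\to L^jm}\qquad(j\le-2),
\]
the other $\hat u_j$ being zero. Indeed, $\hat u_j$ is a holomorphic function of $L^j$ with values in covariances, and so equals a constant plus $O(L^j)$. Write $e^l_j=P(j)\mathbf 1_{j<0}+r_j$ and $y=L^{2\sigma}$. Up to a factor of the form $C^{n+1}$,
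\[
J_n(\sigma)=\sum_{j<0}P(j)y^j+\sum_{j<0}r_jy^j+\sum_{j\ge0}r_jL^{-j}.
\]
On $\cO$ we have $|y|\ge L^{-1/4}$. By \eqref{eq:weights}, the last two sums converge on all of $\cO$ and are bounded by $C\eps^{-l}w_l(0)$. Regard the first sum as a function $\Sigma(y)$ of a free variable $y$, with $P$ fixed. It is bounded by $C\eps^{-l}w_l(0)$ for $|y|\ge2\e$. Since $\deg P\le l$, the function $(y-1)^{l+1}\Sigma(y)$ is a polynomial. The maximum principle gives, for all $y\ne1$,
\[
|\Sigma(y)|\le C\eps^{-l}w_l(0)\big(7/\min(1,|y-1|)\big)^{l+1}.
\]
Finally, $|L^{2\sigma}-1|$ is bounded below for $\sigma\in\cO$ with $|\sigma|\ge\delta$.

(b) Take $\varphi(r)=\chi(r/L)r^{-3}\phi(r)$, and use $\chi(|q|/L)=\sum_{j\ge-1}\eta_j$. The rescaled pieces are $L^{3j}\eta_0|q|^{-3}\phi(L^{-j}|q|)D$. Hence $\hat u$ is bounded in $\cS_0^0$, for $z=L^5$ say, and \eqref{eq:response} gives the claim.

(c) The entries of the electron part of $\cV^{(2)}(q)$, and their first derivatives, are obtained from the responses to electron covariances $u(x)$ equal to $\e^{iq\cdot x}$ or $x_\mu\e^{iq\cdot x}$ times a constant matrix. We insert $u$ at scale $0$. No electron line is created at later scales, so we may then set $\psi=\bar\psi=0$. The first variation of $V_0$ is
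\[
Y_0=\hbar\Delta_uV_0\big|_{\psi=\bar\psi=0}.
\]
It is obtained by contracting the two electron legs in those kernels that have exactly two. The derivatives of $u$ are $O(1+|x|)$. By \eqref{eq:flow}, Lemma~\ref{lem:step} and the remark following \eqref{eq:ST}, $V_0$ has finite norm with the weight $\e^{2\sqrt{\diam}}$. Hence $\sum_{l,n}\eps^l|Y_0^{l,n}|/w_l(0)\le C$. We now solve \eqref{eq:linear} with $\hat u=0$ and with $Y_0$ added to $W_0$, together with the term $\partial_V\cN(\tilde G_0,V_0)Y_0$. The bounds of Lemma~\ref{lem:response} are unchanged, and the sum over $j\ge0$ in \eqref{eq:response} converges uniformly in $q$. Since $S_0=B-B\cV^{(2)}B$, the claim follows.
\end{proof}

\section{Proofs of divergence}

\subsection{The Lamb shift}

\begin{proof}[Proof of Theorem~\ref{thm:lamb}]
Let $I_n(\gamma)=\int_0^\infty d_n\rho_\gamma\,\dd r$, so that $E_n=-2\zeta I_n/\pi$. Fix $\gamma_1\in(0,1)$, and let $\gamma$ vary in a thin complex neighbourhood $\cO$ of $[0,\gamma_1]$, with $\kappa=2M\sqrt{1-\gamma^2}$. The function $\rho_\gamma$ is holomorphic and bounded near $[0,2L]$. For $r>1$ we have $r\rho_\gamma(r)=r^{-2\gamma}\omega_\gamma(1/r)$, where
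\[
\omega_\gamma(s)=\kappa^{1+2\gamma}\,\frac{\sin\big(\pi\gamma-2\gamma\arctan(\kappa s)\big)}{2\gamma\,(1+\kappa^2s^2)^\gamma},\qquad\omega_0(0)=\pi M .
\]
By Proposition~\ref{prop:main}(a) and (b), $I_n$ is holomorphic in $\cO\setminus\{0\}$, and
\begin{equation}\label{eq:Ibound}
|I_n(\gamma)|\le C_\delta^{n+1}n!\qquad(|\gamma|\ge\delta).
\end{equation}
By (F3), for $\gamma$ near $0$,
\begin{equation}\label{eq:principal}
\frac{2I_n(\gamma)}{\omega_\gamma(0)}=y_{n+1}(\gamma)+H_n(\gamma),\qquad y_{n+1}=\int_0^\infty\e^{-\gamma t}P_n(t)\,\dd t=\sum_{k=0}^n\frac{P_n^{(k)}(0)}{\gamma^{k+1}},
\end{equation}
where $H_n$ is holomorphic. The integral is meant for $\re\gamma>0$.

\emph{Proof of (ii).} The bound \eqref{eq:Ibound} gives $R(E)>0$. The function $\gamma^{n+1}I_n(\gamma)/n!$ is holomorphic in $\cO$, and the maximum principle bounds it by $C^{n+1}$. Its value at $0$ is $\pi M\beta_0^n/2$. The functions $v_n=\frac1n\log|\gamma^{n+1}I_n/n!|$ therefore satisfy the hypothesis of (P1), and $v^*(0)\ge\log\beta_0$. Hence $\limsup v_n>-\infty$ outside a polar set, and there $R(E)<\infty$. We conclude by letting $\gamma_1\uparrow1$ along a sequence.

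\emph{Proof of (i).} Apply Cauchy's formula to \eqref{eq:principal} on a small fixed circle $|\gamma|=\delta$. By \eqref{eq:Ibound},
\begin{equation}\label{eq:Hbound}
|P_n(0)|+|P_n'(0)|+\sup_{|\gamma|\le\delta/2}|H_n(\gamma)|\le C^{n+1}n! .
\end{equation}
Thus $f=\bar a(\cdot,0)$ and $\partial_t\bar a(\cdot,0)$ belong to $\cG$. By \eqref{eq:CS}, so does $\beta$. In particular $|\beta_k|\le C^kk!$ for $k\ge1$, and $|f_n|\le C^{n-1}(n-1)!$ for $n\ge2$. From now on, constants do not depend on $\gamma$.

Let $\gamma>0$ and $y=\sum_{n\ge1}y_na^n$. Integrating \eqref{eq:CS} against $\e^{-\gamma t}$ gives $\gamma y=f+\beta\,\partial_ay$. Put $x_n=\gamma(\gamma/\beta_0)^{n-1}y_n/(n-1)!$. Then $x_1=1$ and, for $n\ge2$,
\[
x_n=\Big(\frac\gamma{\beta_0}\Big)^{n-1}\frac{f_n}{(n-1)!}+\sum_{k=0}^{n-2}\frac{\beta_k}{\beta_0}\Big(\frac\gamma{\beta_0}\Big)^k\frac{(n-k-1)!}{(n-1)!}\,x_{n-k-1}.
\]
The first term is at most $(C\gamma)^{n-1}$. For $k\ge2$, the coefficient of $x_{n-k-1}$ is at most $(C\gamma)^k/\binom{n-1}k$. For small $\gamma$, these quantities add up to $O(\gamma n^{-2})$. Let $b=\beta_1/\beta_0^2=9/(4N)$, $x_0=0$ and $X_n=\max_{i\le n}|x_i|\ge1$. We obtain
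\[
x_n=x_{n-1}+\frac{b\gamma}{n-1}\,x_{n-2}+O\big(\gamma n^{-2}X_{n-1}\big).
\]
Hence $|x_n-x_{n-1}|\le C\gamma X_{n-1}/n$ for $n\ge2$, which gives $X_n\le n^{C\gamma}$. Inserting both bounds, and taking $C\gamma\le1/2$, we get
\[
x_n=\Big(1+\frac{b\gamma}{n-1}\Big)x_{n-1}+O\big(\gamma n^{-3/2}\big).
\]
Divide by $\Pi_n=\prod_{i<n}(1+b\gamma/i)\ge1$. The errors are summable, so $x_n/\Pi_n$ converges to a limit $1+O(\gamma)$. Since $\Pi_n\sim n^{b\gamma}/\Gamma(1+b\gamma)$,
\[
y_{n+1}\sim\frac{1+O(\gamma)}{\gamma}\,n!\,n^{b\gamma}\Big(\frac{\beta_0}\gamma\Big)^n .
\]
If $\beta_0/\gamma$ exceeds the constant in \eqref{eq:Hbound}, then $H_n$ is negligible in \eqref{eq:principal}. As $\zeta\omega_\gamma(0)/\pi=M(1+O(\gamma))$, this proves (i).
\end{proof}

\subsection{The electron propagator}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
We treat $\lambda=\xi a$ as an independent variable. In momentum space, multiplication by $(\mu^2x^2)^{-\lambda}$ is convolution with the holomorphic family of distributions
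\[
K_\lambda(q)=\frac{(4\mu^2)^{-\lambda}\,\Gamma(2-\lambda)}{\pi^2\,\Gamma(\lambda)}\,|q|^{2\lambda-4}.
\]
For $\lambda$ near $0$, define
\[
F_n(\lambda)=\frac1{4p^2}\tr\big(i\slashed p\,(K_\lambda*S_{0,n})(p)\big)=\sum_{k\ge0}F_{n,k}\lambda^k .
\]
By (F2),
\begin{equation}\label{eq:cF}
c_n(\xi)=\sum_{k=0}^nF_{n-k,k}\,\xi^k .
\end{equation}

\emph{Step 1: continuation in $\lambda$.} Let $\cO=\{-1/4<\re\lambda<9/8,\ |\im\lambda|<1/(2\log L)\}$. Split $S_{0,n}$ with the cutoff $\chi(|q|/L)$. On functions supported in $|q|\le2L$, pairing with $K_\lambda(p-\cdot)$ is holomorphic in $\cO$ and bounded by the $C^1$ norm. By Proposition~\ref{prop:main}(c), the low momentum part of $F_n$ is holomorphic in $\cO$ and bounded by $C^{n+1}n!$.

The high momentum part is the integral $J_n(\sigma)$ of Proposition~\ref{prop:main}(a), with $f_n=h_n$, $\sigma=1-\lambda$ and
\[
\omega_\sigma(s)=\frac{2(4\mu^2)^{-\lambda}\Gamma(2-\lambda)}{\Gamma(\lambda)}\;\frac1s\int_{\mathbb S^3}\big(1-2s\,p\cdot\hat q+s^2p^2\big)^{\lambda-2}\,\frac{p\cdot\hat q}{p^2}\,\dd\hat q ,
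\]
where $\dd\hat q$ has total mass $1$. The integral vanishes at $s=0$, and $|p|\le1/4$. Hence $\omega_\sigma$ is holomorphic and bounded for $|s|<1$. One computes $\omega_\sigma(0)=(4\mu^2)^{-\lambda}\Gamma(3-\lambda)/\Gamma(\lambda)$.

By (F3) and \eqref{eq:Qlead}, for $n\ge2$ the function $F_n$ has a pole of order $n$ at $\lambda=1$. The function $\tilde F_n=(1-\lambda)^nF_n$ is thus holomorphic in $\cO$, and
\[
\tilde F_n(1)=-\frac1{8\mu^2}\big(\tfrac32+2N\big)\beta_0^{\,n-2}(n-1)! .
\]
With the maximum principle near $\lambda=1$, we get constants $C_1,c_1>0$ such that
\begin{equation}\label{eq:twosided}
\sup_\cO|\tilde F_n|\le C_1^nn!,\qquad|\tilde F_n(1)|\ge c_1^nn!\qquad(n\ge2).
\end{equation}

\emph{Step 2: a large Taylor coefficient at the origin.} Let $\Lambda$ map the unit disc conformally onto $\cO$, with $\Lambda(0)=0$, and let $\Lambda(z_1)=1$. Write $\tilde F_n\circ\Lambda=\sum_kb_kz^k$. Then $|b_k|\le C_1^nn!$. Choose an integer $k_0$ with $C_1|z_1|^{k_0}<c_1$. By \eqref{eq:twosided}, for large $n$,
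\[
\sum_{k\le k_0n}|b_k|\ge\tfrac12c_1^nn! .
\]
Now $b_k$ is a linear combination of the $F_{n,i}$ with $i\le k$. The coefficient of $F_{n,i}$ is a Taylor coefficient of $(1-\Lambda)^n\Lambda^i$, and so is at most $3^n2^i$. Hence there is $c>0$ such that, for large $n$,
\begin{equation}\label{eq:large}
\max_{k\le k_0n}|F_{n,k}|\ge c^nn! .
\end{equation}

\emph{Step 3: conclusion.} Let $\nu=1/(2k_0+2)$. The set where the theorem fails is the union over $A\in\mathbb N$ of the compact sets
\[
\{\xi:\ |\xi|\le A,\ |c_n(\xi)|\le A^{n+1}n!^{\,\nu}\ \text{for all }n\}.
\]
Suppose that one of them is not polar. Then (P2), Cauchy's inequality and \eqref{eq:cF} give
\begin{equation}\label{eq:BW}
|F_{n,k}|\le C^{n+k+1}(n+k)!^{\,\nu}\qquad\text{for all }n,k .
\end{equation}
For $k\le k_0n$ we have $(n+k)!\le C^nn!^{\,k_0+1}$, so $|F_{n,k}|\le C^{n+1}n!^{1/2}$. This contradicts \eqref{eq:large}.
\end{proof}

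\subsection{Other definitions of the mass and of the field}

\begin{proof}[Proof of Corollary~\ref{cor:scheme}]
Suppose first that $k\in\cG$. The bounds of Section~\ref{sec:flow} are uniform for complex $m$. By Lemma~\ref{lem:gevrey}, Proposition~\ref{prop:main} holds after the substitution. The substitution shifts $t$ by a series without constant term. It therefore preserves (F3), including $\beta_0$, $\beta_1$ and \eqref{eq:Qlead}. So the proof of Theorem~\ref{thm:lamb} applies unchanged. If also $Z_\psi\in\cG$, the same holds for Theorem~\ref{thm:prop}.

If $k\notin\cG$, we apply Lemma~\ref{lem:gevrey} to $E/a$. The one-loop function
\[
d_1(r)=8N\int_0^1x(1-x)\log\big(1+x(1-x)r^2/m^2\big)\,\dd x
\]
has $\partial_md_1<0$, and $\rho_\gamma>0$. Hence $\partial_mE_1\ne0$, and the new series has $R(E)=0$ for every $\gamma\in(0,1)$.

It remains to treat the propagator when $k$ and $Z_\psi$ are not both in $\cG$. We show that the theorem then holds with $\nu=1$. Let $F(a,\lambda;m)=\sum a^nF_n(\lambda)$ and $F'=Z_\psi F(a,\lambda;m+k)$. If the theorem fails with $\nu=1$, then \eqref{eq:BW} holds for $F'$ with $\nu=1$. So every $\partial_\lambda^iF'|_{\lambda=0}$ is in $\cG$, and so is every $\partial_\lambda^i\log F'|_{\lambda=0}$. For $i\ge1$, the latter series does not involve $Z_\psi$.

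The function $\partial_m\log F_0(\lambda)$ equals $-2m/(p^2+m^2)$ at $\lambda=0$. It tends to $0$ as $\lambda\to1$, because $F_0$ has there a simple pole whose residue does not depend on $m$. It is thus not constant, and $\partial_m\partial_\lambda^i\log F_0(0)\ne0$ for some $i\ge1$. Lemma~\ref{lem:gevrey} gives $k\in\cG$. The case $i=0$ then gives $Z_\psi\in\cG$, a contradiction.
\end{proof}

\subsection{Massless electrons}\label{sec:massless}

This section does not use Section~\ref{sec:flow}. The exact dependence on the momentum given by (F4) takes its place. We choose units with $4\mu^2=1$, and rescale $a$ and $\xi$ so that $\beta_0=1$ and $\xi a$ is unchanged. Put $\cD=\beta\partial_a+\gamma_\psi$ and $f=f(\cdot,0)$. The operator $\cD$ raises the order in $a$, so any power series in $\cD$ acts on formal series. By (F4), $f(\cdot,t)=\e^{t\cD}f$ and $\cD f\neq0$.

The Fourier transform of $\slashed x(4/x^2)^s/(2\pi^2x^4)$ is $-i\slashed p\,\cM(s)/p^2$, where
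\[
\cM(s)=(p^2)^s\,\frac{\Gamma(1-s)}{\Gamma(2+s)} .
\]
The identity (F2) replaces $s$ by $s+\xi a$. Therefore
\begin{equation}\label{eq:T}
p^2\sum_nc_n(\xi)a^n=T_\xi f,\qquad T_\xi=\sum_{k\ge0}\frac{(\xi a)^k}{k!}\,\cM^{(k)}(\cD).
\end{equation}

Fix $\rho<\min(R(\beta),R(\gamma_\psi))$. Let $\cB_\rho$ be the space of series with $\|\cdot\|_\rho<\infty$, and let $\cB_\rho^n$ be the subspace of multiples of $a^n$. If $u(0)=0$ and $\phi\in\cB^n_\rho$, then
\begin{equation}\label{eq:mult}
\|u\phi\|_\rho\le\|u\|_\rho\|\phi\|_\rho/(n+1),
\end{equation}
because $\binom{i+k}k\ge n+1$ for $i\ge n$ and $k\ge1$. The operator $a^2\partial_a$ maps $a^i/i!$ to $i(i+1)\,a^{i+1}/(i+1)!$, so it multiplies the norm of $a^i$ by $\rho\,i/(i+1)$. Writing $\cD=a^2\partial_a+(\beta/a^2-1)a^2\partial_a+\gamma_\psi$, we obtain
\begin{equation}\label{eq:isometry}
\big|\,\|\cD\phi\|_\rho-\rho\|\phi\|_\rho\big|\le\frac C{n+1}\|\phi\|_\rho\qquad(\phi\in\cB_\rho^n).
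\end{equation}
Since $\cD$ maps $\cB^n_\rho$ to $\cB_\rho^{n+1}$, its spectral radius is at most $\rho$. A function holomorphic in a disc of radius larger than $\rho$ thus defines a bounded function of $\cD$ on $\cB_\rho$.

\begin{lemma}\label{lem:range}
Let $\rho>1$. If $(1-\cD)^{-k}f\in\cB_\rho$ for all $k\ge0$, then $\cD f=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:isometry}, there are $n\ge1$ and $c>0$ such that $\|(s-\cD)\phi\|_\rho\ge c\|\phi\|_\rho$ for all $\phi\in\cB_\rho^n$ and $s\in[0,1]$. Let $\phi=\cD^nf$. Call $s$ \emph{good} if $\phi\in(s-\cD)^k\cB^n_\rho$ for every $k$. The point $1$ is good by assumption.

Let $s_0\in[0,1]$ be good, and write $\phi=(s_0-\cD)^k\phi_k$. Then $(s_0-\cD)\phi_{k+1}=\phi_k$ and $\|\phi_k\|_\rho\le c^{-k}\|\phi\|_\rho$. For $|s-s_0|<c$, the series $\phi(s)=\sum_{k\ge0}(s_0-s)^k\phi_{k+1}$ converges in $\cB_\rho^n$ and solves $(s-\cD)\phi(s)=\phi$. Differentiating this identity in $s$ shows that $s$ is good. After finitely many steps, $0$ is good. Then $\phi$ is a multiple of every power of $a$, so $\phi=0$. Finally, $\cD$ is injective on series without constant term, so $\cD f=0$.
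\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:massless}]
Suppose that the theorem fails. Then there is $\rho_1>1$ such that $R(T_\xi f)\ge\rho_1$ on a non-polar set of $\xi$.

\emph{Step 1: all gauges have Borel radius at least $1$.} Let $\rho<1$. Both $\cM$ and $1/\cM$ are holomorphic in the unit disc. So $\cM(\cD)$ is invertible on $\cB_\rho$, and $\|\cM^{(k)}(\cD)\|\le C^{k+1}k!$. As $\|a^k\|_\rho=\rho^k/k!$, the operator $T_\xi$ is bounded on $\cB_\rho$, locally uniformly in $\xi\in\C$. By \eqref{eq:mult}, $T_\xi-\cM(\cD)$ maps $\cB_\rho^n$ to $\cB_\rho^{n+1}$ with norm $O(1/(n+1))$. The Neumann series for $T_\xi^{-1}$ therefore converges on $\cB_\rho$. Since $T_\xi$ is injective on formal series, one gauge with $T_\xi f\in\cB_\rho$ gives $f\in\cB_\rho$. It follows that $\|T_\xi f\|_\rho$ is locally bounded on $\C$, for every $\rho<1$.

\emph{Step 2: all gauges have Borel radius at least $\rho_1$.} Apply (P1) to $v_n=\frac1n\log|c_n(\xi)/n!|$. By Step 1, $v^*\le0$ on $\C$. A subharmonic function on $\C$ that is bounded above is constant. Since $v^*=v\le-\log\rho_1$ at some point, this bound holds everywhere. By (P1) again, $\limsup\sup_{|\xi|\le1}v_n\le-\log\rho_1$. Cauchy's inequality in $\xi$ and \eqref{eq:T} give
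\[
R\big(\cM^{(k)}(\cD)f\big)\ge\rho_1\qquad\text{for every }k\ge0 .
\]

\emph{Step 3: the pole at $s=1$.} Fix $\rho>1$ smaller than $2$, $\rho_1$, $R(\beta)$ and $R(\gamma_\psi)$. The function $(1-s)\cM(s)$ is holomorphic and has no zero in $|s|<2$. The case $k=0$ of Step 2 therefore gives $(1-\cD)^{-1}f\in\cB_\rho$, and so $f\in\cB_\rho$. In the disc $|s|<2$, the only singularity of $\cM^{(k)}$ is a pole at $s=1$ of exact order $k+1$. By induction on $k$, Step 2 gives $(1-\cD)^{-k-1}f\in\cB_\rho$ for all $k$. Lemma~\ref{lem:range} yields $\cD f=0$, which contradicts (F4).
\end{proof}

\end{document}
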